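\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Radiative trapping of moving kinks]{Radiative trapping of moving kinks in discrete Klein-Gordon lattices with parabolic wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the long-time behavior of a moving kink in an undamped discrete Klein-Gordon lattice. Simulations have long indicated that such a kink radiates, slows down and is trapped by the lattice. We prove this for double-well potentials which are parabolic near their minima and have a sharp maximum. When the coupling $d$ is large, every kink whose energy exceeds the rest energy by at most a small constant, independent of $d$, is eventually confined to one lattice cell. The Peierls-Nabarro barrier is only $\mathcal O(d^{-1/2})$, and kinks in this energy range can travel a distance of order $\sqrt d$ sites or more before they stop. For the piecewise parabolic potential we also identify the final state. Unless the kink stays balanced near the top of the barrier, the solution is eventually the sum of the stationary intersite kink and a linear wave. Well-separated kinks and antikinks of this type freeze into a stationary multi-kink.
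\end{abstract}

\maketitle

\section{Introduction}

Kinks in one-dimensional lattices model dislocations in crystals, fluxons in Josephson arrays and domain walls in ferroelectrics \cite{BK}. The basic equation is the discrete Klein-Gordon equation
\begin{equation}\label{eq:KG}
\ddot u_n=d(\Delta_2u)_n-f(u_n),\qquad (\Delta_2u)_n=u_{n+1}-2u_n+u_{n-1},
\end{equation}
where $d>0$ is the coupling strength and $f=P'$ for an onsite potential $P$ with degenerate minima. Sinusoidal and quartic potentials give the discrete sine-Gordon (Frenkel-Kontorova) and $\phi^4$ models. A third classical choice, for which the linear theory is explicit, is the piecewise parabolic potential
\begin{equation}\label{eq:AC}
P(u)=\tfrac12(|u|-1)^2,
\end{equation}
whose periodic version was studied by Atkinson and Cabrera \cite{AC}.

The lattice breaks translation invariance, and the resulting Peierls-Nabarro barrier supports stationary states which have no continuum counterpart. Parker, Kevrekidis and Aceves \cite{PKA} used Lin's method to construct stationary multi-kinks of \eqref{eq:KG} and to locate their point spectrum; see \cite{RHB} for recent related results. They also proposed the study of the time evolution of data with the asymptotics of a multi-kink. This leads to the question of whether stationary states describe the long-time behavior of kinks which are initially in motion.

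For a single kink, the expected answer goes back to the simulations of Peyrard and Kruskal \cite{PK}. A moving kink resonates with the linear waves of the lattice and loses energy to them. It slows down until it can no longer cross the barrier, and is then trapped, although the equation is conservative. This scenario is supported by formal perturbation theory \cite{IM,BWE,KW}. Mathematical work on moving lattice kinks has concentrated on traveling waves, which typically carry oscillatory tails of infinite energy \cite{AC,KT,ACR,IP,BSZ}. In the continuum, asymptotic stability of kinks is known for several models \cite{KK,KMM,CLY}, but there a kink can keep its velocity forever. On lattices, asymptotic stability results such as \cite{Bambusi} concern small perturbations of a state at rest. We know of no proof, for any onsite potential in \eqref{eq:KG}, that kinks with enough energy to cross the barrier must stop.

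In this paper, we prove the Peyrard-Kruskal trapping for all double-well potentials which are parabolic near their minima and have a corner at their maximum. The corner may be smoothed on a small scale. The result holds for all solutions in an energy window whose width is independent of $d$, and is therefore at least of order $\sqrt d$ times the barrier. We assume nothing about internal modes, threshold resonances or the Fermi golden rule, and the data need only have finite energy. For \eqref{eq:AC}, we also determine the final state and deduce that the multi-kinks of the type considered in \cite{PKA} arise as limits of moving kinks and antikinks. The sine and quartic potentials can be approximated by potentials in our class, but they are not themselves covered.

The strategy follows that of Komech and Spohn \cite{KS} and Komech and Komech \cite{KoKo} for particles and oscillators coupled to fields: limits of a solution as $t\to\infty$ do not radiate, and this restricts their time spectrum. (See \cite{FG} for another model of friction by radiation.) The new step is the analysis of nonradiating kinks. The force exerted by the corner is determined by a step function $b(t)$, which is the position of the kink rounded to the midpoint of a bond. We show that in the absence of radiation, and in the limit of large coupling, a rescaling of $b$ has no high frequencies. It is then an entire function of time, and it cannot have steps. A balance of forces at low frequency excludes the remaining possibility of an arbitrarily slow drift.

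The outline is as follows. Section \ref{sec:bg} contains the hypotheses and the necessary background. The results are stated in Section \ref{sec:results}, and their limitations are discussed in Section \ref{sec:concl}. The proofs are given in the appendices.

\section{Mathematical background}\label{sec:bg}

We place the minima of the potential at $\pm1$ and normalize their curvature to $1$. We first fix a potential $P_0$ which does not depend on $d$.

\begin{hypothesis}\label{hyp:P}
The function $P_0$ is even, smooth on $[0,\infty)$ and positive on $[0,1)$. There is $a\in(0,1)$ such that $P_0(u)=\frac12(|u|-1)^2$ for $|u|\ge a$. Finally, $\gamma=-P_0'(0+)>0$.
\end{hypothesis}

We can then write $P_0'=f_0-\gamma\sgn$, where $f_0$ is odd and $f_0'$ is bounded and Lipschitz. The next hypothesis allows the corner to be rounded off. It involves a parameter $\theta>0$.

\begin{hypothesis}\label{hyp:g}
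The nonlinearity in \eqref{eq:KG} is $f=f_0-\gamma g$. Either $g=\sgn$, or $g$ is an odd Lipschitz function with $|g|\le1$ and $g(u)=\sgn u$ for $|u|\ge\theta d^{-1/2}$.
\end{hypothesis}

Let $P$ be the primitive of $f$ which equals $P_0$ for $|u|\ge\theta d^{-1/2}$. The energy is
\[
\mathcal H(u)=\sum_{n\in\Z}\Big(\frac12\dot u_n^2+\frac d2(u_{n+1}-u_n)^2+P(u_n)\Big).
\]
A \emph{kink solution} is a solution of \eqref{eq:KG}, defined for $t\in\R$, such that $(u_n-\sgn n)_n$ is a $C^1$ function of $t$ with values in $\ell^2(\Z)$ and locally Lipschitz derivative. If $g$ is Lipschitz, the Cauchy problem has a unique global solution and $\mathcal H$ is conserved. If $g=\sgn$, we require \eqref{eq:KG} for almost every $t$ and allow $\sgn0$ to take any value in $[-1,1]$. Such solutions are obtained by smoothing $g$ and passing to the limit. All of them conserve $\mathcal H$, since $\dot u_n\sgn u_n=\frac{d}{dt}|u_n|$ almost everywhere. Our results apply to each of them.

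\begin{remark}
If $P_0$ is given by \eqref{eq:AC}, then $f(u)=u-g(u)$. When $g$ is smooth and concave on $[0,\infty)$, this is a smooth nonlinearity of the type considered in \cite{PKA}. In general, the sine-Gordon and $\phi^4$ nonlinearities, suitably normalized, are uniform limits on $[-1,1]$ of functions $P_0'$ satisfying Hypothesis \ref{hyp:P}.
\end{remark}

Let $W=\sqrt{2P_0}$ on $[-1,1]$, and let $W(u)=1-|u|$ elsewhere. The continuum kink $U$, its slope at the center, and its energy are given by
\[
U'=W(U),\quad U(0)=0,\qquad \beta=U'(0)>0,\qquad E_0=\int_{-1}^1W(u)\,du=\int_\R (U')^2dx .
\]
The configurations $u_n=U((n-X)/\sqrt d)$ have energy $E_0\sqrt d+\mathcal O(d^{-1/2})$, uniformly in $X\in\R$. For large $d$, conservation of energy therefore does not confine a kink whose energy exceeds $E_0\sqrt d$ by a fixed amount. We define the \emph{position} $X(t)$ of a kink solution as the zero of the piecewise linear interpolant of $n\mapsto u_n(t)$. This zero is unique in the energy range considered below.

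Small oscillations about $\pm1$ obey the free equation
\begin{equation}\label{eq:free}
\ddot v_n=d(\Delta_2v)_n-v_n ,
\end{equation}
whose frequencies fill the band $1\le|\tau|\le\sqrt{1+4d}$. We call its $\ell^2$ solutions \emph{free waves}. By stationary phase and density, every free wave tends to $0$ in $\ell^\infty$ as $t\to\infty$.

For the potential \eqref{eq:AC}, with $d$ large and $\theta$ small, the stationary intersite kink is
\[
k_n=-k_{1-n}=1-\frac{2r}{1+r}\,r^{-n}\quad(n\ge1),\qquad r=\frac{1+2d+\sqrt{1+4d}}{2d}.
\]
It satisfies $|k_n|\ge\frac13d^{-1/2}$ for all $n$.

\section{Trapping of kinks}\label{sec:results}

Our main result states that a moving kink stops. The proof is given in Appendix \ref{sec:proof1}.

\begin{theorem}\label{th:trap}
Assume Hypothesis \ref{hyp:P}, and fix $\eta\in(0,1/4)$. The following holds for all sufficiently small $\delta>0$. Let $d\ge\delta^{-4}$, assume Hypothesis \ref{hyp:g} with $\theta\le\delta$, and let $u$ be any kink solution with
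\begin{equation}\label{eq:energy}
\mathcal H(u)\le E_0\sqrt d+\delta .
\end{equation}
Then the position $X(t)$ is well defined, and there are an integer $n_0$ and a time $t_0$ such that
\[
n_0-\eta\le X(t)\le n_0+1+\eta\qquad\text{for all }t\ge t_0 .
\]
\end{theorem}

Thus no site other than $n_0$ and $n_0+1$ changes sign after time $t_0$. In particular, this energy range contains no traveling kink of finite energy, whether steady, modulated or chaotic. It does contain kinks which move a long way, as the next result shows. Its proof is in Appendix \ref{sec:proof3}.

\begin{proposition}\label{prop:travel}
In the setting of Theorem \ref{th:trap}, let $h=d^{-1/2}$ and
\[
u_n(0)=U(hn),\qquad \dot u_n(0)=-\sqrt{\delta h/E_0}\;U'(hn).
\]
Then \eqref{eq:energy} holds, and $X(t)\ge c\,\delta\sqrt d$ for some $t>0$. The constant $c>0$ depends only on $P_0$.
\end{proposition}

For the piecewise parabolic potential we can say what happens after the kink is trapped. The proof is given in Appendix \ref{sec:proof2}.

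\begin{theorem}\label{th:final}
In the setting of Theorem \ref{th:trap}, let $P_0(u)=\frac12(|u|-1)^2$. Then there are $n_0$ and $t_0$ such that one of the following holds.
\begin{enumerate}
\item[(i)] There is a free wave $v$ such that $u_n(t)=k_{n-n_0}+v_n(t)$ for all $n$ and all $t\ge t_0$. In particular, $u(t)$ converges uniformly to a stationary intersite kink.
\item[(ii)] $|X(t)-n_0|\le\eta$ for all $t\ge t_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In case (ii), the kink remains near the top of the barrier forever. This case cannot be omitted, since it contains the stationary onsite kink.
\end{remark}

Stationary multi-kinks now appear as final states of moving ones. Let $c_i=(-1)^{i+1}$ for $i\ge1$. Let $c_0=-1$ if the number $m$ of kinks and antikinks is even, and $c_0=0$ if it is odd. The following is proved in Appendix \ref{sec:proof3}.

\begin{corollary}\label{cor:multi}
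Let $g$ be Lipschitz, and let $u^1,\dots,u^m$ be solutions as in Theorem \ref{th:final}(i), with final positions $n_1,\dots,n_m$. Then there is $N_0$ such that the following holds for all integers $M_1,\dots,M_m$ with $M_{i+1}-M_i\ge N_0$. The solution of \eqref{eq:KG} which has the same Cauchy data at $t=0$ as $c_0+\sum_ic_iu^i_{n-M_i}(t)$ is, for all large $t$, the sum of a free wave and the stationary multi-kink
\[
c_0+\sum_{i=1}^mc_i\,k_{n-M_i-n_i}.
\]
\end{corollary}

\section{Conclusions and future challenges}\label{sec:concl}

We have shown that radiation alone stops a moving kink in a class of Hamiltonian lattices. For the piecewise parabolic potential, a kink which does not stay on top of the barrier converges to a stationary kink, and well-separated kinks converge to a stationary multi-kink.

The same statement for the discrete sine-Gordon equation remains open, and both features of Hypothesis \ref{hyp:P} matter in our proof. The parabolic wells make the far field linear, so that emitted waves do not return. The corner makes the emission strong enough to be detected, whereas for an analytic potential it is expected to be exponentially small. The bound \eqref{eq:energy} limits the speed of the kink to $\mathcal O(d^{1/4})$ sites per unit time, which is small compared with the sound speed $\sqrt d$. It would be interesting to reach a fixed fraction of the sound speed, to bound the stopping distance from above, and to treat kinks which are close enough to exchange radiation while they move.

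\appendix

\section{Proof of Theorem \ref{th:trap}}\label{sec:proof1}

Let $h=d^{-1/2}\le\delta^2$ and $\eps=\sqrt{\delta h}$. We write $u(t,x)=u_n(t)$ for $x=hn$, and $\Delta_h=d\Delta_2$. Norms, integrals and the pairing $(\cdot,\cdot)$ of lattice functions are sums with weight $h$. The piecewise linear interpolant of $u$ is $\tilde u$, and the $H^1$ norm of a lattice function is that of its interpolant. We put $\langle y\rangle=1+|y|$. Constants depend only on $P_0$, and $\delta$ is always sufficiently small.

With $\sigma=g(u)$ and $G(u)=u-f_0(u)$, equation \eqref{eq:KG} implies
\begin{gather}
u_{tt}-\Delta_hu+u=F,\qquad F=G(u)+\gamma\sigma,\label{eq:wave}\\
|\sigma|\le1,\qquad \sigma=\sgn u\ \text{ where }|u|>\delta h.\label{eq:sigma}
\end{gather}
The function $G'$ is Lipschitz and vanishes for $|u|\ge a$.

\subsection{The shape of the kink}

\begin{lemma}\label{lem:shape}
For every $t$, the function $\tilde u(t,\cdot)$ has a zero $s(t)$ such that
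\begin{equation}\label{eq:shape}
\|u_t\|_{L^2}+\|\tilde u-U(\cdot-s)\|_{H^1}\le C\eps .
\end{equation}
\end{lemma}

\begin{proof}
We use Bogomolny's rearrangement of the energy \cite{Bog}. By \eqref{eq:energy}, $\|\tilde u_x\|_{L^2}\le C$, and $|u|\le1/2$ at no more than $C/h$ sites. Replacing $P$ by $P_0$ thus changes $h\mathcal H$ by at most $C\delta h$. Let $Z$ be the union of the bonds on which $u$ changes sign, so that $|Z|\le C$. The function $P_0(u)+\gamma|u|$ has bounded second derivative. Hence the lattice integral of $P_0(u)$ differs from $\int P_0(\tilde u)\,dx$ by at most $Ch^2+Ch\int_Z|\tilde u_x|\,dx$. Let $e=\tilde u_x-W(\tilde u)$. Since $\int W(\tilde u)\tilde u_x\,dx=E_0$, we obtain
\begin{equation}\label{eq:bog}
\|u_t\|_{L^2}^2+\|e\|_{L^2}^2\le C\delta h+Ch|Z|^{1/2}.
\end{equation}
In particular, $\|e\|_{L^2}^2\le Ch$.

Let $s$ be a zero of $\tilde u$, and let $w=\tilde u-U(\cdot-s)$. Then $w(s)=0$ and $w_x=W(\tilde u)-W(U(\cdot-s))+e$. Gronwall's inequality controls $w$ on any fixed interval around $s$. Outside a sufficiently long such interval, the equation is $w_x=-\sgn(x-s)w+e$ as long as $w$ is small. It follows that $\|w\|_{H^1}\le C\|e\|_{L^2}$. Since also $|w(x)|\le\|w\|_{H^1}|x-s|^{1/2}$, all zeros of $\tilde u$ lie within $Ch$ of $s$. Therefore $|Z|\le Ch$, and the right side of \eqref{eq:bog} is at most $C\delta h$.
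\end{proof}

We call a pair $(u,\sigma)$ which satisfies \eqref{eq:wave}--\eqref{eq:shape} for $t\in\R$ a \emph{slow kink}. Only these properties will be used from now on. Since a bond has length $h$, \eqref{eq:shape} gives $|u_t|+|\tilde u_x-U'(x-s)|\le C\sqrt\delta$ pointwise. Thus $s=hX$ is the only zero of $\tilde u$, and
\begin{equation}\label{eq:local}
\tilde u(t,x)=\beta(x-s)\big(1+\mathcal O(\sqrt\delta+|x-s|)\big),\qquad |\dot s|\le C\sqrt\delta\le\tfrac14 .
\end{equation}
For $|t-t'|\le1$ we have $\|u(t)-u(t')\|_{L^2}\le C\eps|t-t'|$. By \eqref{eq:shape}, this gives $|s(t)-s(t')|\le C\eps$, and then $\|u(t)-u(t')\|_{H^1}\le C\eps$. Interpolating and using \eqref{eq:local}, we find that for all $t,t'$
\begin{equation}\label{eq:holder}
|s(t)-s(t')|+\|u(t)-u(t')\|_{L^\infty}\le C\eps\big(|t-t'|^{1/2}+|t-t'|\big).
\end{equation}
We fix a constant $R\ge1$ such that $\pm u>a$ and $\sigma=\pm1$ for $\pm(x-s)\ge R$.

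By \eqref{eq:local}, at most one site has $|u|\le\delta h$. Hence there is a number $b(t)$ with
\[
\sigma(t,x)=\max\big\{-1,\min\{1,\,2(x-b(t))/h\}\big\},\qquad |b-s|\le h .
\]
If the distance from $s$ to $h\Z$ exceeds $C\delta h$, then $b$ is the midpoint of the bond containing $s$. The difference $\sigma(t')-\sigma(t)$ has one sign, and its integral is $-2(b(t')-b(t))$.

\subsection{Limit solutions do not radiate}

Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi_{\le\lambda}$ be the Fourier multiplier in time with symbol $\chi(\tau/\lambda)$, and let $\Pi_\lambda=\Pi_{\le\lambda}-\Pi_{\le\lambda/2}$. The kernel of $\Pi_\lambda$ is $\lambda\psi(\lambda t)$, where $\psi$ is a Schwartz function with mean zero. We consider frequencies
\begin{equation}\label{eq:range}
\Lambda\le\lambda\le\lambda_1=\delta^{1/4}/h,\qquad\text{and put}\qquad\mu=\mu_\lambda=\lambda^{-1}+h^2\lambda^2 .
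\end{equation}
Here $\Lambda$ is a large constant, so that $\mu\le\Lambda^{-1}+\sqrt\delta$ is as small as we need. The constants in Lemmas \ref{lem:kernel} and \ref{lem:high} do not depend on $\Lambda$.

For $\tau$ in the band, define the wavenumber $\xi(\tau)$, with the sign of $\tau$ and $|\xi|\le\pi/h$, by $\tau^2=1+4h^{-2}\sin^2(h\xi/2)$. Let $\chi_1$ be smooth and even, equal to $1$ for $\frac12\le|\tau|\le2$ and supported in $\frac14\le|\tau|\le4$. For real $t$ and $x$, set
\[
K(t,x)=\frac1{2\pi}\int\chi_1\Big(\frac\tau\lambda\Big)\frac{h\,e^{i(\tau t-\xi|x|)}}{2i\sin(h\xi)}\,d\tau,\qquad
\Phi(t,x)=\frac1{2\pi}\int\chi_1\Big(\frac\tau\lambda\Big)e^{i(\tau t-\xi x)}\,d\tau .
\]
On the lattice, $K$ is the retarded fundamental solution of \eqref{eq:wave}, filtered in time by $\chi_1(\tau/\lambda)$. Every translate of $\Phi$ is a free wave. Convolution with $K$ or $\Phi$ is taken in space and time.

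\begin{lemma}\label{lem:kernel}
Let $\mathcal M(t,x)=\mathbf 1_{\{||t|-|x||\le C_0\mu|x|\}}+\langle\lambda(|t|-|x|)\rangle^{-4}$, with $C_0$ a suitable constant. Then
\begin{equation}\label{eq:kernel}
|K|+\lambda^{-1}(|K_x|+|\Phi|)+\lambda^{-2}|\Phi_x|\le C\mathcal M .
\end{equation}
For a slow kink, $|x-s(t)|\le2R$, $z_0\in\R$ and $y\ge0$, we have
\begin{gather}
\int\sup_{|z-z_0|\le y}\mathcal M(t-t',x-s(t')-z)\,dt'\le C\mu(1+|z_0|+\lambda y),\label{eq:curve}\\
\iint\mathcal M(t-t',x-x')\langle x'-s(t')\rangle^{-3}\,dx'\,dt'\le C\mu.\label{eq:tube}
\end{gather}
The part of the last integral with $|t-t'|+|x-x'|\ge T$ tends to $0$ uniformly as $T\to\infty$.
\end{lemma}

\begin{proof}
On the support of $\chi_1(\tau/\lambda)$, we have $|\partial_\tau^j(\xi-\tau)|\le C_j\mu\lambda^{1-j}$. The left side of \eqref{eq:kernel} is always bounded. Outside the set in the indicator, the $\tau$ derivative of either phase is at least $\frac12||t|-|x||$ in modulus, and the $j$th derivative is at most $C_j\lambda^{1-j}||t|-|x||$ for $j\ge2$. Integration by parts gives \eqref{eq:kernel}.

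We may assume $C_0\mu\le1/4$. Let $A(t')=|x-s(t')-z_0|$. On each side of $t'=t$, the function $|t-t'|-A(t')$ is monotone, with slope at least $3/4$ in modulus. The second term of $\mathcal M$ therefore contributes at most $C(\lambda^{-1}+y)$ to \eqref{eq:curve}. The first term vanishes unless $||t-t'|-A|\le y+C_0\mu(A+y)$, which forces $A\le C(1+|z_0|+y)$. This set of $t'$ has measure at most $C(y+\mu\langle z_0\rangle)$, and \eqref{eq:curve} follows.

To obtain \eqref{eq:tube}, take $y=h$ in \eqref{eq:curve} and integrate in $z_0$ against $\langle z_0\rangle^{-3}$. The same computation bounds the contribution of large $|x'-s(t')|$. In the rest of the tail, $|t-t'|$ is large and $|x-x'|\le\frac23|t-t'|$, so that $\mathcal M\le C\langle t-t'\rangle^{-4}$.
\end{proof}

We have $F(t-\rho,x)=F(t,x)$ when $|x-s(t)|\ge R+|\rho|$. Since $\psi$ has mean zero, it follows that $|\Pi_\lambda F|\le C\langle x-s(t)\rangle^{-3}$. We say that a slow kink is \emph{nonradiating} if, for every $\lambda$ in \eqref{eq:range} and whenever $|x-s(t)|\le R$,
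\begin{equation}\label{eq:NR}
\Pi_\lambda u=K*\Pi_\lambda F,\qquad \Phi*\Pi_\lambda F=0 .
\end{equation}
Here $x$ is a site in the first identity and any real number in the second. The first says that no waves come in from infinity, and the second that none are emitted.

\begin{lemma}\label{lem:limit}
Let $(u,\sigma)$ be a slow kink, let $t_i\to\infty$, and let $x_i$ be a site nearest to $s(t_i)$. Along a subsequence, the translates $(u,\sigma)(t_i+t,x_i+x)$ converge to a nonradiating slow kink. At each site, $u$ and $u_t$ converge locally uniformly and $\sigma$ converges weak-$*$. The position converges locally uniformly.
\end{lemma}

\begin{proof}
Here $h$ and $\lambda$ are fixed. Since $u_{tt}$, $\sigma$ and $\dot s$ are bounded, a subsequence converges, and \eqref{eq:wave}--\eqref{eq:shape} pass to the limit. By the last statement of Lemma \ref{lem:kernel}, it suffices to prove \eqref{eq:NR} for $u$ itself at points $(t_*,x_*)$ with $|x_*-s(t_*)|\le2R$, up to errors which tend to $0$ as $t_*\to\infty$. By the same statement, the times $t'<0$ may be dropped from both convolutions.

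The function $v=\Pi_\lambda u$ solves \eqref{eq:wave} with right side $\Pi_\lambda F$, and $(v,v_t)$ is bounded in $L^2\times L^2$. By Duhamel's formula, for $t>0$ it is the sum of a free wave and the retarded solution with source $\mathbf 1_{t>0}\Pi_\lambda F$. We apply the filter $\chi_1(\tau/\lambda)$, which leaves $v$ unchanged. The free wave and the effect of negative times both tend to $0$ as $t_*\to\infty$. This proves the first identity.

For the second, let $z(t)$ be the Cauchy data at time $0$ of the free wave which has the same data as $v$ at time $t$. Then $z(t)$ is bounded in $L^2\times L^2$, so it has a weak limit $z_+$ along some sequence of times tending to $\infty$. Let $\varphi(t,x)=\Phi(t_*-t,x_*-x)$, and let $\Omega(\varphi,v)=(\varphi,v_t)-(\varphi_t,v)$. The form $\Omega$ is conserved for pairs of free waves, and $\frac d{dt}\Omega(\varphi,v)=(\varphi,\Pi_\lambda F)$. Hence
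\[
\int_0^\infty(\varphi,\Pi_\lambda F)\,dt=\Omega\big(\varphi|_{t=0},\,z_+-z(0)\big).
\]
As $t_*\to\infty$, the data of $\varphi$ at $t=0$ are bounded in $L^2\times L^2$. They tend to $0$ at each site, because $|x_*|\le t_*/4+\mathcal O(1)$. Thus they tend to $0$ weakly, and the right side tends to $0$.
\end{proof}

\subsection{High frequencies}

For a slow kink, define the finite quantities
\[
\mathcal N_\lambda=\sup_{|x-s(t)|\le R}|\Pi_\lambda u(t,x)|,\qquad
\mathcal B_\lambda=\sup_t|\Pi_\lambda b(t)|,\qquad
\kappa_\lambda=h+\sup_{|t-t'|\le1/\lambda}|s(t)-s(t')| .
\]

\begin{lemma}\label{lem:high}
For a nonradiating slow kink and $\lambda$ as in \eqref{eq:range}, we have $\mathcal N_\lambda\le C\mu_\lambda\kappa_\lambda$. If in addition $\lambda\le h^{-2/3}$, then $\mathcal B_\lambda\le C(\delta h+\lambda\kappa_\lambda^2)$.
\end{lemma}

\begin{proof}
We omit the subscripts on $\mathcal N,\mathcal B,\kappa,\mu$, and note that $\lambda\kappa\le C$ and $\mathcal B\le C\kappa$. By \eqref{eq:holder},
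\[
G(u(t-\rho,x))-G(u(t,x))-G'(u(t,x))\big(u(t-\rho,x)-u(t,x)\big)=\mathcal O(\eps^2\langle\rho\rangle^2),
\]
and this expression vanishes for $|x-s(t)|\ge R+|\rho|$. Integrating against $\lambda\psi(\lambda\rho)$ gives
\begin{equation}\label{eq:smooth}
|\Pi_\lambda G(u)|\le C(\mathcal N+\delta h)\langle x-s(t)\rangle^{-3}.
\end{equation}

Next, $\Pi_\lambda\sigma(t')=\int\lambda\psi(\lambda\rho)\big(\sigma(t'-\rho)-\sigma(t')\big)\,d\rho$. The difference in the integrand is supported within $y=C\kappa\langle\lambda\rho\rangle$ of $s(t')$. Its $L^1$ norm is at most $2y$, and its integral is $-2(b(t'-\rho)-b(t'))$. We replace $K(t-t',x-x')$ by $K(t-t',x-s(t'))$ on its support, and estimate the error by the bound on $K_x$ and \eqref{eq:curve}. For $|x-s(t)|\le R$, this yields
\begin{equation}\label{eq:point}
K*\Pi_\lambda\sigma(t,x)=-2\int K(t-t',x-s(t'))\,\Pi_\lambda b(t')\,dt'+\mathcal O(\mu\lambda\kappa^2).
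\end{equation}
The first identity in \eqref{eq:NR}, together with \eqref{eq:curve}, \eqref{eq:tube} and \eqref{eq:smooth}, now gives
\[
\mathcal N\le C\mu(\mathcal N+\mathcal B+\delta h+\lambda\kappa^2).
\]
Since $\mu$ is small, we conclude that
\begin{equation}\label{eq:N}
\mathcal N\le C\mu(\mathcal B+\delta h+\lambda\kappa^2)\le C\mu\kappa .
\end{equation}

Suppose now that $\lambda\le h^{-2/3}$, so that $\lambda\mu\le2$. Formula \eqref{eq:point} holds with $\Phi$ in place of $K$ and with error $\mathcal O(\lambda\kappa^2)$. We take $x=s(t)$. Since $|s(t)-s(t')|\le\frac14|t-t'|$, \eqref{eq:kernel} gives
\[
|\Phi(t-t',s(t)-s(t'))-\Phi(t-t',0)|\le C\lambda^2\kappa\langle\lambda(t-t')\rangle^{-3}.
\]
Convolution in time with $\Phi(\cdot,0)$ leaves $\Pi_\lambda b$ unchanged. Hence
\[
\Phi*\Pi_\lambda\sigma(t,s(t))=-2\Pi_\lambda b(t)+\mathcal O(\lambda\kappa^2).
\]
The second identity in \eqref{eq:NR}, with \eqref{eq:tube} and \eqref{eq:smooth}, gives
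\[
2\gamma\mathcal B\le C(\mathcal N+\delta h+\lambda\kappa^2).
\]
We insert the first inequality of \eqref{eq:N}, and absorb the term $C\mu\mathcal B$ using $\gamma>0$.
\end{proof}

Frequencies above $\lambda_1/2$ contribute at most $C\|u_t\|_{L^\infty}/\lambda_1\le C\delta^{1/4}h$ to $u$. For a nonradiating slow kink, $\Lambda\le\lambda_0\le\lambda_1$ and $|x-s(t)|\le R$, we therefore have
\begin{equation}\label{eq:sum}
|u-\Pi_{\le\lambda_0}u|(t,x)\le C\delta^{1/4}h+C\sum_{\lambda=2^i\lambda_0\le\lambda_1,\ i\ge1}\mu_\lambda\kappa_\lambda .
\end{equation}

The next lemma is the main step. In it, $h$, $s$ and $b$ depend on the index $j$.

\begin{lemma}\label{lem:blow}
Consider a sequence of nonradiating slow kinks with parameters $\delta_j\to0$. For large $j$,
\begin{equation}\label{eq:slow}
|s(t)-s(t')|\le2h\qquad\text{whenever }|t-t'|\le1 .
\end{equation}
Let $t_j$ be any times, and let $x_j$ be a site nearest to $s(t_j)$. Along a subsequence, $(s(t_j+\cdot)-x_j)/h$ converges locally uniformly to a function $S$, and $(b(t_j+\cdot)-x_j)/h$ converges locally weak-$*$ to a function $B$. For some integer $n$, either
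\[
\mathrm{(I)}\quad B\equiv n+\tfrac12\ \text{ and }\ n\le S\le n+1,\qquad\text{or}\qquad\mathrm{(II)}\quad S\equiv n .
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the smaller of $1$ and $\inf\{|t-t'|:|s(t)-s(t')|\ge2h\}$. We first bound $\ell$ from below. By \eqref{eq:holder}, $\kappa_\lambda\le h+C\eps\lambda^{-1/2}$. With $\lambda_0=h^{-1/3}$, the right side of \eqref{eq:sum} is then at most $C\delta^{1/4}h$. Again by \eqref{eq:holder},
\[
|\partial_t\Pi_{\le\lambda_0}u|\le C\eps\lambda_0^{1/2}=C\delta^{1/2}h^{1/3}.
\]
If $s$ moves by $2h$, then by \eqref{eq:local} the value of $u$ at the nearest site changes by at least $\beta h$. It follows that
\begin{equation}\label{eq:ell}
\ell\ge c\,\delta^{-1/2}h^{2/3}.
\end{equation}

We now rescale time by $\ell$, and define
\[
S_j(t)=\frac{s(t_j+\ell t)-x_j}h,\qquad B_j(t)=\frac{b(t_j+\ell t)-x_j}h,\qquad Y_j(t)=-\frac{u(t_j+\ell t,x_j)}{\beta h}.
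\]
All three are bounded by $C\langle t\rangle$. By \eqref{eq:local}, $Y_j-S_j\to0$ locally uniformly. Fix $M\ge\Lambda$. By \eqref{eq:ell}, $\Lambda\le M/\ell\le h^{-2/3}$ for large $j$. Moreover, $\kappa_\lambda\le3h$ for $\lambda\ge1/\ell$. Thus \eqref{eq:sum}, with $\lambda_0=M/\ell$, gives
\[
|Y_j-\Pi_{\le M}Y_j|\le C/M+C\delta_j^{1/4}
\]
on any compact set, once $j$ is large. The functions $\Pi_{\le M}Y_j$ are equicontinuous on compact sets, and $M$ is arbitrarily large. Hence a subsequence of $S_j$ converges locally uniformly to a continuous function $S$. We may assume that $B_j$ converges locally weak-$*$ to some $B$.

The second part of Lemma \ref{lem:high} gives $|\Pi_MB_j|\le C(\delta_j+h^{1/3})$. Therefore $\Pi_MB=0$ for every $M\ge\Lambda$. The Fourier transform of $B$ thus has compact support, and $B$ is the restriction of an entire function.

Suppose that $n<S<n+1$ on some interval. On each compact subinterval, $B_j=n+\frac12$ for large $j$. By analyticity, $B\equiv n+\frac12$. The same reasoning shows that $S$ cannot enter any other cell, and we are in case (I). If there is no such interval, then $S$ is continuous and integer valued, which is case (II).

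In both cases, the oscillation of $S$ is at most $1$. If $\ell<1$ for infinitely many $j$, we could choose $t_j$ so that $S_j$ has oscillation at least $2$ on $[-2,2]$, which is a contradiction. Hence $\ell=1$ for large $j$, and the lemma follows.
\end{proof}

\subsection{Low frequencies}

Lemma \ref{lem:blow} still allows a drift which is too slow to be seen on bounded time intervals. We exclude this by showing that $s$ and $b$ have the same average. Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$ and with Fourier transform supported in $[-1,1]$. Let $\phi_T(t)=T^{-1}\phi(t/T)$.

\begin{lemma}\label{lem:low}
Suppose that a slow kink satisfies \eqref{eq:slow}. If $T$ exceeds a certain constant and $hT\le1$, then
\[
|\phi_T*(s-b)|\le Ch\big(T^{-1}+\sqrt\delta\,T^2\big).
\]
\end{lemma}

\begin{proof}
After a translation, it suffices to consider $t=0$, with $|s(0)|\le h$. Then $|s(t)|+|b(t)|\le Ch\langle t\rangle$. The lattice function $w=u-U$ satisfies $\|w(t)\|_{H^1}\le C(\eps+h\langle t\rangle)$.

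The function $U$ is odd and smooth on $[0,\infty)$, and $U''=f_0(U)-\gamma\sgn x$. With $\sgn0=0$, it follows that $\Delta_hU=f_0(U)-\gamma\sgn x+\mathcal O(h^2e^{-|x|})$ at every site. Let $L=-\Delta_h+f_0'(U)$. Then
\begin{equation}\label{eq:w}
w_{tt}+Lw=\gamma(\sigma-\sgn x)+\mathcal R,\qquad\|\mathcal R(t)\|_{L^2}\le C(\delta h+h^2\langle t\rangle^2).
\end{equation}
The function $\sigma-\sgn x$ has one sign, has integral $-2b$, and is supported in $|x|\le Ch\langle t\rangle$.

Let $V=U'>0$. On $\R$, we have $-V''+f_0'(U)V=2\gamma\delta_0$, where $\delta_0$ is the Dirac mass. The operator $-\partial_x^2+f_0'(U)$ has essential spectrum $[1,\infty)$. If it has a ground state below $1$, pairing this positive function with $V$ shows that the eigenvalue is positive. The operator is therefore coercive on $H^1$. Its quadratic form at $\tilde w$ differs from $(Lw,w)$ by $\mathcal O(h\|w\|_{H^1}^2)$, so $L$ is coercive uniformly for small $h$. Taylor expansion on each side of $0$ also gives, for any lattice function $z\in H^1$,
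\begin{equation}\label{eq:LV}
(z,LV)=2\gamma z(0)+\mathcal O(h\|z\|_{H^1}).
\end{equation}

Let $\bar w=\phi_T*w$, and let $\mathcal W=\sup_t\langle t/T\rangle^{-2}\|\bar w(t)\|_{H^1}$, which is finite. Since $\bar w=\Pi_{\le1/T}\bar w$, we have
\[
\|\bar w_{tt}(t)\|_{H^1}\le CT^{-2}\langle t/T\rangle^2\mathcal W .
\]
We convolve \eqref{eq:w} with $\phi_T$, and use coercivity and the embedding $L^1\subset H^{-1}$. This gives $\mathcal W\le C(T^{-2}\mathcal W+hT)$, and hence $\mathcal W\le ChT$.

Finally, we pair the convolved equation at $t=0$ with $V$. Since $V(x)=\beta+\mathcal O(|x|)$ and $w(t,0)=u(t,0)$, \eqref{eq:LV} yields
\[
2\gamma\,\big(\phi_T*u(\cdot,0)\big)(0)=-2\gamma\beta\,(\phi_T*b)(0)+\mathcal O\big(h/T+\delta h+h^2T^2\big).
\]
By \eqref{eq:local}, $u(t,0)=-\beta s(t)+\mathcal O(\sqrt\delta\,h\langle t\rangle+h^2\langle t\rangle^2)$. The lemma follows.
\end{proof}

\subsection{End of the proof}\label{sec:end}

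Fix $T$ so large that $C/T\le1/10$ in Lemma \ref{lem:low}, and let $\bar X=\phi_T*X$. Consider the limits in Lemma \ref{lem:blow}. In case (I), Lemma \ref{lem:low} gives $|\phi_T*S-n-\frac12|\le\frac1{10}$. In case (II), $\phi_T*S=n$. Arguing by contradiction along a sequence $\delta_j\to0$, we obtain the following for all sufficiently small $\delta$. For every nonradiating slow kink and at every time, there is an integer $n$ such that either
\[
|\bar X-n-\tfrac12|\le\tfrac18,\quad|X-n-\tfrac12|\le\tfrac12+\tfrac\eta2,
\qquad\text{or}\qquad
|\bar X-n|\le\tfrac18,\quad|X-n|\le\tfrac\eta2 .
\]

Now let $u$ be the solution in Theorem \ref{th:trap}. By Lemmas \ref{lem:shape} and \ref{lem:limit}, the same alternative holds for $u$ at all large times, with $\frac18$ replaced by $\frac15$ and $\frac\eta2$ by $\eta$. The function $\bar X$ is continuous, and the intervals of radius $\frac15$ about the points of $\frac12\Z$ are disjoint. Hence $\bar X$ eventually stays in one of them. There are therefore $n_0$ and $t_0$ such that either
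\begin{equation}\label{eq:caseI}
|\bar X(t)-n_0-\tfrac12|\le\tfrac15\quad\text{and}\quad n_0-\eta\le X(t)\le n_0+1+\eta\qquad\text{for all }t\ge t_0,
\end{equation}
or $|X(t)-n_0|\le\eta$ for all $t\ge t_0$. This proves Theorem \ref{th:trap}.\qed

\section{Proof of Theorem \ref{th:final}}\label{sec:proof2}

Here $G=0$ and $\gamma=1$. By Section \ref{sec:end}, it suffices to show that \eqref{eq:caseI} implies (i). We may take $n_0=0$. For $t\ge t_0$, the function $v=u-k$ is bounded in $L^2$ together with $v_t$. It solves \eqref{eq:wave} with a right side which is supported on the two sites $0$ and $h$. Its values there are $p_0$ and $-p_1$, where
\[
p_0(t)=1+\sigma(t,0)\ge0,\qquad p_1(t)=1-\sigma(t,h)\ge0 .
\]

Consider a limit of $u$ along times tending to $\infty$, taken without translating in space. We keep the same notation for the limit. It is a nonradiating slow kink with $|\bar X-\frac12|\le\frac15$ at all times. Since the source is now confined to two fixed sites, the proof of Lemma \ref{lem:limit} applies directly to $v$. It does so for any smooth cutoff $\omega(\tau)$ with compact support in the interior of the band, and for both signs of $\xi$ in $\Phi$, because the kernels are Schwartz functions of $t$ at each site. In the second identity of \eqref{eq:NR}, we may thus use the free waves
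\[
\int\omega(\tau)e^{i\tau t}\,\frac{\sin(\xi(h-x))}{\sin(h\xi)}\,d\tau\qquad\text{and}\qquad
\int\omega(\tau)e^{i\tau t}\,\frac{\sin(\xi x)}{\sin(h\xi)}\,d\tau .
\]
Each of them vanishes at one of the two sites. We conclude that the Fourier transforms of $p_0$ and $p_1$ both vanish for $1<|\tau|<2/h$.

We claim that $p_0=p_1=0$ if $\delta$ is small enough. Otherwise there is a sequence $\delta_j\to0$ of such limits in which one of the two functions, which we call $p^j$, is nonzero. Let $A_j=\sup_t\int_t^{t+1}p^j$, and choose $t_j$ with $\int_{t_j}^{t_j+1}p^j\ge A_j/2$. Along a subsequence, the nonnegative functions $p^j(t_j+\cdot)/A_j$ converge weakly to a nonzero measure $p$ whose mass on unit intervals is uniformly bounded. Since $2/h\to\infty$, the Fourier transform of $p$ is supported in $[-1,1]$. Hence $p$ is an entire function.

On the other hand, by Lemma \ref{lem:blow} we may assume that $X(t_j+\cdot)$ converges locally uniformly to a function $S$. Since $|\phi_T*S-\frac12|\le\frac15$, case (II) is excluded. Therefore $0<S<1$ on some interval. On a fixed subinterval, $p^j(t_j+\cdot)=0$ for large $j$. Thus $p$ vanishes on an interval, which is a contradiction.

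In every limit, $v$ is therefore a free wave. By the first identity in \eqref{eq:NR}, its time spectrum does not meet the interior of the band, and so $v=0$. Returning to the original solution, we have shown that $u(t)\to k$ at each site. Consequently $p_0=p_1=0$ for all large $t$, and from then on $u-k$ solves \eqref{eq:free}.\qed

\section{Proofs of Proposition \ref{prop:travel} and Corollary \ref{cor:multi}}\label{sec:proof3}

\begin{proof}[Proof of Proposition \ref{prop:travel}]
The data satisfy $h\mathcal H=E_0+\frac12\delta h+\mathcal O(h^2)$, so \eqref{eq:energy} holds. Consider the momentum $Q=-\int\tilde u_t\tilde u_x\,dx$, for which $Q(0)=\sqrt{E_0}\,\eps\,(1+\mathcal O(h))$. With $f_n=f_0(u_n)-\gamma\sigma_n$, summation by parts gives
\[
\dot Q=\sum_n\tfrac12(f_n+f_{n+1})(u_{n+1}-u_n).
\]
This is the trapezoid rule for $\int_{-1}^1P_0'=0$. At most two bonds meet the set $\{|\tilde u|\le\delta h\}$, and each contributes an error $\mathcal O(h)$. The other bonds contribute at most $C\sum(u_{n+1}-u_n)^2\le Ch$. Hence $|\dot Q|\le Ch$.

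Let $w=\tilde u-U(\cdot-s)$ and $\zeta=E_0s-\int w\,U'(x-s)\,dx$. Then $|\zeta-E_0s|\le C\eps$. By \eqref{eq:shape} and \eqref{eq:local},
\[
\dot\zeta=-\int\tilde u_t\,U'(x-s)\,dx+\dot s\int w\,U''(x-s)\,dx=Q+\mathcal O(\sqrt\delta\,\eps).
\]
Thus $\dot\zeta\ge\frac12\sqrt{E_0}\,\eps$ up to a time $t=c'\eps/h$. At that time, $s(t)\ge2c\,\eps^2/h-C\eps\ge c\,\delta$ for a constant $c>0$. Since $X=s\sqrt d$, the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:multi}]
Choose $t_1\ge0$ such that, for $t\ge t_1$, each $u^i$ is the sum of a stationary kink and a free wave $v^i$ with $\|v^i(t)\|_{\ell^\infty}\le h/(20m)$. On $[0,t_1]$, the superposition $w=c_0+\sum_ic_iu^i_{\cdot-M_i}$ solves \eqref{eq:KG} up to the error
\[
g(w)-c_0-\sum_ic_i\,g(u^i_{\cdot-M_i}).
\]
For large $N_0$, this error is supported within a bounded distance of the points $M_i$, and it tends to $0$ uniformly as $N_0\to\infty$. By Gronwall's inequality, the difference between the data of $w$ and of the true solution at time $t_1$ tends to $0$ in $\ell^2\times\ell^2$.

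For large $N_0$, the multi-kink in the statement is at least $h/4$ in modulus at every site, and it is an exact equilibrium. At time $t_1$, the true solution differs from it by the data of a free wave which is bounded by $h/10$ for all $t\ge t_1$. Adding this free wave to the multi-kink does not change $g(u)$ at any site. The sum therefore solves \eqref{eq:KG} for $t\ge t_1$, and by uniqueness it is the true solution.
\end{proof}

\end{document}
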